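# Perfect squares and Galvin's conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $k\ge2$, Galvin's conjecture in dimension $k$ is the statement

$\otimes_k$: every finite colouring of $[\mathbb R]^k$ takes at most $k!(k-1)!$ values on the $k$-subsets of some set homeomorphic to $\mathbb Q$.

It holds for $k=2$ and is known to fail if $2^{\aleph_0}\le\aleph_{k-2}$. We show that a small continuum is not the only obstruction. For $k\ge3$, $\otimes_k$ implies

$\oplus$: if $\eta_\alpha\in{}^\omega\omega$ ($\alpha<2^{\aleph_0}$) are distinct and an $F_\sigma$ set contains $(\eta_\alpha,\eta_\beta)$ whenever $\alpha<\beta$, then it contains all pairs of distinct members of some perfect set.

Hence Martin's Axiom refutes $\otimes_k$ for every $k\ge3$, whatever the size of the continuum. We also prove the consistency of a set mapping on the pairs of $\aleph_\omega$ with no infinite free set.

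## Annotated Content

**§0 Introduction**

[The problem, the results, earlier work and notation.]

**§1 Colourings with countably many colours**

[From $\otimes_k$, which concerns finitely many colours, we get a canonical form for colourings of pairs by $\omega$ colours (1.5).]

**§2 Triangles and perfect squares**

[The canonical form yields perfect squares (2.1). So $\otimes_k$ fails if $\mathfrak b=2^{\aleph_0}$ (2.2), and also in Shelah's models for large squares (2.4).]

**§3 Infinitely many colours on a chain**

[Some set of reals of size $\mathfrak b$ has a colouring of triples taking all colours on each copy of $\mathbb Q$ in it.]

**§4 A related problem on free sets**

[Putting ranks into forcing conditions, we get a set mapping on the pairs of $\aleph_\omega$ with no infinite free set.]

## §0 Introduction

The main result is:

$(*)_1$ if $\mathfrak b=2^{\aleph_0}$, then some colouring of $[\mathbb R]^3$ by 48 colours takes at least 13 values on every copy of $\mathbb Q$. Moreover, $\otimes_k$ fails for all $k\ge3$.

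The hypothesis follows from MA, hence from PFA and from Martin's Maximum.

The number $k!(k-1)!$ comes from combining Sierpiński's colouring with the order of splitting levels, as in Blass [Bl]. Baumgartner [Ba86] showed that no finite bound is possible for colourings of the pairs of $\mathbb Q$ itself. Shelah [Sh288] obtained, from a large cardinal, a model with large continuum in which some finite bound works for $\mathbb R$ in each dimension. Raghavan and Todorcevic [RT20] proved $\otimes_2$ from large cardinals, and Inamdar [In] proved it in ZFC.

In higher dimensions, Raghavan and Todorcevic [RT23] showed that if $2^{\aleph_0}=\aleph_n$, then some colouring of $[\mathbb R]^{n+2}$ by $\omega$ colours takes all values on every copy of $\mathbb Q$. This says nothing about triples once $2^{\aleph_0}\ge\aleph_2$, and nothing about any dimension once $2^{\aleph_0}>\aleph_\omega$. The problem it leaves is whether these inequalities imply the conjecture, perhaps with the help of a forcing axiom. By $(*)_1$ they do not, and no lower bound on the continuum does.

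The idea comes from Shelah's work on large squares [Sh522]. There a pair of reals is coloured by finite information about the closed set containing it. A perfect square appears when the points of a finite configuration can be doubled again and again without changing the colours, and a rank measures how long this can go on. We show that $\otimes_3$ makes such doubling possible forever. This gives

$(*)_2$ $\otimes_k$ implies $\oplus$, for each $k\ge3$.

The device of comparing an integer attached to a point with the level at which a later point splits from it is in the spirit of [Ba86].

For suitable sets of reals we get infinitely many colours:

$(*)_3$ in ZFC there are a set $A\subseteq\mathbb R$ of size $\mathfrak b$ and a colouring of $[A]^3$ taking all $\omega$ colours on each copy of $\mathbb Q$ in $A$.

For triples, [RT23] gives this for sets of size $\aleph_1$. Our colouring is a variant of Todorcevic's oscillation [To]; compare its use on three reals in [VW].

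The last section treats another problem where the known counterexamples stop below $\aleph_\omega$. A set $X$ is *free* for $F:[\kappa]^2\to[\kappa]^{<\omega}$ if $\gamma\notin F(x,y)$ for all distinct $\gamma,x,y\in X$. Komjáth [Ko] forced such an $F$ on $\aleph_2$ with no infinite free set. Komjáth and Shelah [KoSh] did this for each fixed $\aleph_n$; see also [MoSh]. We prove

$(*)_4$ it is consistent that some $F:[\aleph_\omega]^2\to[\aleph_\omega]^{<\omega}$ has no infinite free set.

As in [Sh522] and [KoSh], the conditions carry ranks which survive the amalgamation of a $\Delta$-system. The argument of [KoSh] descends through finitely many cardinals. We treat all the $\aleph_n$ at once, in the manner of Baumgartner [Ba76]. The new point is that a rank at one level is obtained from ranks at higher levels.

### Notation

For distinct sequences $x,y$, let $\Delta(x,y)$ be the first place where they differ. Let $[\sigma]$ be the set of infinite sequences extending $\sigma$. A set is *crowded* if it is nonempty and has no isolated points. We write $f<^*h$ if $f(m)<h(m)$ for all but finitely many $m$.

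Fix a well-order $\prec$ of ${}^\omega2$ of type $2^{\aleph_0}$. The word "above" refers to $\prec$. For $X\subseteq{}^\omega2$ put $X_\sigma=X\cap[\sigma]$. We call $\sigma$ a *splitting node* of $X$ if $X_{\sigma^\frown0}$ and $X_{\sigma^\frown1}$ are both nonempty.

## §1 Colourings with countably many colours

**Definition 1.1.** 1) A set is *tidy* if it is crowded and has order type $\omega$ under $\prec$.

2) Let $x_0,\dots,x_{k-1}\in{}^\omega2$ be lexicographically increasing. The *type* of $\{x_0,\dots,x_{k-1}\}$ records the order $\prec$ on the indices and all comparisons among the numbers $\Delta(x_i,x_{i+1})$. The type is *strict* if these numbers are distinct. There are $k!(k-1)!$ strict types.

3) The *orientation* of a pair $u\prec u'$ is the digit $u(\Delta(u,u'))$.

Nonempty relatively open subsets of a tidy set are tidy and cofinal in it. Cofinite subsets of a tidy set are tidy.

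**Claim 1.2.** 1) If a crowded set is split into finitely many pieces, some piece contains a crowded set.

2) Every crowded set contains a tidy set. This holds for any well-order of a separable metric space.

3) Every tidy set realizes all strict types. In particular it has pairs of both orientations.

*Proof.* 1) Some piece is dense in a nonempty relatively open subset.

2) Take a countable crowded subset $Z$ of least order type. No proper initial segment of $Z$ contains a crowded set. Hence $Z$ has no last element, and every nonempty relatively open subset of $Z$ is cofinal in $Z$. Choose an increasing $\omega$-sequence meeting every member of a countable base of $Z$. It is dense in $Z$, hence crowded.

3) Start with the whole set and perform the $k-1$ splittings in the required order, each at a splitting node longer than all those used before. This gives $k$ nonempty relatively open sets. Each is cofinal, so we can pick a point from each in any prescribed $\prec$-order. $\square_{1.2}$

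**Claim 1.3.** Assume $\otimes_k$ for some $k\ge3$. For every finite colouring $c$ of $[{}^\omega2]^3$ there is a tidy set on which $c(t)$ depends only on the type of $t$.

*Proof.* Both $\mathbb Q$ and $\mathbb R\setminus\mathbb Q$ embed topologically in ${}^\omega2$. Using disjoint clopen targets, we get an injection $\mathbb R\to{}^\omega2$ which is an embedding on each of these two pieces. Pull colourings back along it and use 1.2(1),(2). We see that every finite colouring of $[{}^\omega2]^k$ takes at most $k!(k-1)!$ values on some tidy set.

Colour a $k$-set by its type together with the values of $c$ on its triples, listed by lexicographic position. Let $Y$ be a tidy set with at most $k!(k-1)!$ colours. By 1.2(3), on $Y$ the type determines the colour.

Fix $w\subseteq Y$ with $k-3$ elements. Choose $\sigma$ such that $Y_\sigma\ne\emptyset$, $w\cap[\sigma]=\emptyset$, and $|\sigma|>\Delta(x,y)$ for all distinct $x,y\in w$. Let $X$ consist of the points of $Y_\sigma$ above all members of $w$. For $t\in[X]^3$, the type of $t$ determines both the type of $t\cup w$ and the position of $t$ in it. So it determines $c(t)$. $\square_{1.3}$

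**Claim 1.4.** Let $U$ be tidy and $\gamma:U\to\omega$. Suppose that for $u\prec u'$ in $U$, the truth values of
$$\gamma(u)=\gamma(u')\qquad\text{and}\qquad\gamma(u)<\Delta(u,u')$$
depend only on the orientation of the pair. Then $\gamma$ is constant.

*Proof.* Take any $u\in U$. As $u$ is not isolated, there is $u'\in U$ above $u$ with $\Delta(u,u')>\gamma(u)$. Let $j$ be the orientation of this pair. Then the inequality holds for every pair of orientation $j$.

Let $\tau$ be a splitting node of $U$. For each $w\in U_{\tau^\frown j}$ there is $w'\in U_{\tau^\frown(1-j)}$ above $w$. This pair has orientation $j$, so $\gamma(w)<\Delta(w,w')=|\tau|$.

Thus $\gamma$ is bounded on a tidy set, and by 1.2(1) it is constant on a smaller tidy set. That set has pairs of both orientations. So the equality $\gamma(u)=\gamma(u')$ holds for both orientations, that is, for all pairs in $U$. $\square_{1.4}$

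**Claim 1.5.** Assume $\otimes_k$ for some $k\ge3$, and let $g:[{}^\omega2]^2\to\omega$. There is a tidy $X$ such that:

$(\boxplus)$ for each splitting node $\sigma$ of $X$ and each $i<2$, the function $g$ is constant on the pairs $u\prec v$ with $u\in X_{\sigma^\frown i}$ and $v\in X_{\sigma^\frown(1-i)}$.

*Proof.* Every triple can be written uniquely as $\{u,u',v\}$ with $u\prec u'$ and $\Delta(u,u')>\Delta(u,v)$. Its type is determined by three data:

- the digit $u(\Delta(u,v))$;
- the position of $v$ relative to $u,u'$ in $\prec$;
- the orientation of $u\prec u'$.

Let $c$ record the truth values of
$$g(u,v)=g(u',v)\qquad\text{and}\qquad g(u,v)<\Delta(u,u').$$
Let $X$ be given by 1.3. Fix $\sigma$ and $i$, and put $U=X_{\sigma^\frown i}$ and $V=X_{\sigma^\frown(1-i)}$. First we have:

$(a)$ for each $u\in U$, the value $g(u,v)$ is the same for all $v\in V$ above $u$.

[Why? For $u\prec v\prec v'$ with $v,v'\in V$, the type of $\{u,v,v'\}$ depends only on the orientation of $v\prec v'$. So 1.4 applies to the function $g(u,\cdot)$ on the part of $V$ above $u$.]

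Call this value $\gamma(u)$. It remains to prove:

$(b)$ $\gamma$ is constant on $U$.

[Why? Given $u\prec u'$ in $U$, choose $v\in V$ above both. Then $g(u,v)=\gamma(u)$ and $g(u',v)=\gamma(u')$. The type of $\{u,u',v\}$ depends only on the orientation of $u\prec u'$. So 1.4 applies to $\gamma$.] $\square_{1.5}$

## §2 Triangles and perfect squares

The next theorem is a counterpart of [Sh522, 1.12]. The hypothesis on the rank is replaced by $\otimes_k$, and only half of a square is needed.

**Theorem 2.1.** Assume $\otimes_k$ for some $k\ge3$. Let $B\subseteq{}^\omega\omega\times{}^\omega\omega$ be $F_\sigma$, and let $\eta_\alpha$ ($\alpha<2^{\aleph_0}$) be distinct.

1) If $(\eta_\alpha,\eta_\beta)\in B$ whenever $\alpha<\beta$, then there is a perfect $P$ with $(a,b)\in B$ for all distinct $a,b\in P$.

2) If in addition $(\eta_\alpha,\eta_\alpha)\in B$ for all $\alpha$, we can have $P\times P\subseteq B$.

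*Proof.* 1) Using $\prec$, index the $\eta$'s by ${}^\omega2$, so that $u\prec v$ implies $(\eta_u,\eta_v)\in B$. Write $B=\bigcup_nT_n$ with each $T_n$ closed. For $u\prec v$, let $g(u,v)$ be an integer coding

- the least $n$ with $(\eta_u,\eta_v)\in T_n$;
- the finite sequence $\eta_u\restriction(\Delta(\eta_u,\eta_v)+1)$.

Take $X$ as in 1.5. For a splitting node $\sigma$ of $X$ and $i<2$, let $n_{\sigma,i}$ and $a_{\sigma,i}$ be the two constant values given by $(\boxplus)$. Every $u\in X_{\sigma^\frown i}$ has a point of $X_{\sigma^\frown(1-i)}$ above it, so $\eta_u$ extends $a_{\sigma,i}$. Next:

$(a)$ $a_{\sigma,0}$ and $a_{\sigma,1}$ are incomparable.

[Why? Say $|a_{\sigma,i}|\le|a_{\sigma,1-i}|$. Take $u\prec v$ with $u\in X_{\sigma^\frown i}$ and $v\in X_{\sigma^\frown(1-i)}$. Then $\eta_u$ and $\eta_v$ differ at $|a_{\sigma,i}|-1$, which lies in the domain of both sequences.]

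$(b)$ if $\tau$ is a splitting node extending $\sigma^\frown i$, then each $a_{\tau,j}$ properly extends $a_{\sigma,i}$.

[Why? All $\eta_u$ with $u\in X_\tau$ extend $a_{\sigma,i}$. So any two of them first differ at a place $\ge|a_{\sigma,i}|$.]

The closure $\bar X$ is perfect and has the same splitting nodes as $X$. For $x\in\bar X$ let
$$\zeta(x)=\bigcup\{a_{\sigma,x(|\sigma|)}:\sigma\text{ is a splitting node and }x\in[\sigma]\}.$$
By $(a)$ and $(b)$, $\zeta$ is a continuous injection of $\bar X$ into ${}^\omega\omega$. It satisfies $\zeta(u)=\eta_u$ for $u\in X$. Hence $P=\zeta[\bar X]$ is perfect.

Let $x\ne y$ be in $\bar X$, say $x\in[\sigma^\frown i]$ and $y\in[\sigma^\frown(1-i)]$. Nonempty relatively open subsets of $X$ are cofinal. So there are $u_m\in X_{\sigma^\frown i}$ and $v_m\in X_{\sigma^\frown(1-i)}$ with $u_m\to x$, $v_m\to y$ and $u_m\prec v_m$. All the pairs $(\eta_{u_m},\eta_{v_m})$ lie in the closed set $T_{n_{\sigma,i}}$. Therefore $(\zeta(x),\zeta(y))$ lies in it too.

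2) Let $g(u,v)$ also code the least $n$ with $(\eta_u,\eta_u)\in T_n$. Fix a splitting node $\sigma$ of $X$. By $(\boxplus)$ this number is constant on $X_{\sigma^\frown0}$. Use the image under $\zeta$ of the closure of $X_{\sigma^\frown0}$. $\square_{2.1}$

**Conclusion 2.2.** Suppose there is a $<^*$-increasing sequence of length $2^{\aleph_0}$ in ${}^\omega\omega$. Then $\otimes_k$ fails for every $k\ge3$. In fact some colouring of $[\mathbb R]^3$ by 48 colours takes at least 13 values on every copy of $\mathbb Q$.

The hypothesis holds if $\mathfrak b=2^{\aleph_0}$, and hence under MA.

*Proof.* The relation $<^*$ is $F_\sigma$, and it never contains both $(a,b)$ and $(b,a)$. So 2.1(1) fails for it.

For $k=3$, the proof of 2.1 applies $\otimes_3$ to just one colouring. It is the pullback to $\mathbb R$ of the colouring by the type (12 values) and by the function $c$ of 1.5 (4 values). So this colouring takes more than 12 values on every copy of $\mathbb Q$.

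If $\mathfrak b=2^{\aleph_0}$, the sequence is built by recursion. $\square_{2.2}$

Since MA is consistent with arbitrarily large continuum, this proves $(*)_1$ and answers the problem stated in §0. Shelah's rank gives a second source of counterexamples.

**Fact 2.3** ([Sh522, 1.7 and 1.13]). Suppose $\kappa=\kappa^{\aleph_0}<\lambda_{\omega_1}(\aleph_0)$, where $\lambda_{\omega_1}(\aleph_0)\ge\aleph_{\omega_1}$ is the cardinal defined there from the rank. Then some c.c.c. forcing makes $2^{\aleph_0}=\kappa$ and adds an $F_\sigma$ subset of ${}^\omega2\times{}^\omega2$ which contains a square $A\times A$ with $|A|=\kappa$ but no perfect square.

**Conclusion 2.4.** In each of the models of 2.3, $\otimes_k$ fails for all $k\ge3$.

*Proof.* By 2.1(2). $\square_{2.4}$

## §3 Infinitely many colours on a chain

We identify ${}^\omega\omega$ with the irrationals. The following gives $(*)_3$, since there is always a $<^*$-increasing sequence of length $\mathfrak b$.

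**Theorem 3.1.** Let $A\subseteq{}^\omega\omega$ be well-ordered by $<^*$. Some $c:[A]^3\to\omega$ takes all values on every crowded subset of $A$.

*Proof.* For $p,q,r\in{}^\omega\omega$ and $N<\omega$, define $L(p,q,r;N)$ by recursion on $N$.

- If there is no $m<N$ with $q(m)\le p(m)$, the value is $0$.
- Otherwise, with $m$ the largest such number, the value is $1+L(r,p,q;m)$.

This depends only on the restrictions of $p,q,r$ to $N$. For $p<^*q<^*r$, the value is the same for all large $N$; call it $c_0(p,q,r)$.

Let $X\subseteq A$ be crowded. By 1.2(2) we may assume that $X$ has order type $\omega$ under $<^*$. We choose $x_0<^*x_1<^*\cdots$ in $X$. Write $m_i$ for the largest $m$ with $x_{i+1}(m)\le x_i(m)$, or $-1$ if there is none.

The first three points are arbitrary. Given $x_{i+2}$, choose $M>m_{i+1}$ with $x_i(M)<x_{i+2}(M)$. Then choose $x_{i+3}>^*x_{i+2}$ in $X$ agreeing with $x_i$ on $[0,M]$. This gives $m_{i+2}\ge M>m_{i+1}$.

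So for $i\ge1$ we have $m_i<m_{i+1}$, and
$$\begin{aligned}c_0(x_{i+1},x_{i+2},x_{i+3})&=1+L(x_{i+3},x_{i+1},x_{i+2};m_{i+1})\\&=1+L(x_i,x_{i+1},x_{i+2};m_{i+1})\\&=1+c_0(x_i,x_{i+1},x_{i+2}).\end{aligned}$$
Thus $c_0$ takes all sufficiently large values on $X$. Let $c$ be $c_0$ followed by a function $\omega\to\omega$ which takes each value infinitely often. $\square_{3.1}$

**Remark 3.2.** Theorem 3.1 does not transfer to $\mathbb R$, because a bijection between $\mathbb R$ and $A$ need not preserve crowded sets. We do not decide whether, under MA, some finite number larger than 12 works for all colourings of $[\mathbb R]^3$.

## §4 A related problem on free sets

**Theorem 4.1.** Assume GCH. In some cardinal preserving extension there is $F:[\aleph_\omega]^2\to[\aleph_\omega]^{<\omega}$ with no infinite free set.

*Proof.* **Stage A: the forcing.** A condition is a sequence $p=\langle(s_n,F_n,r_n):n<\omega\rangle$ satisfying (a), (b) and (c) below.

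(a) $s_n\subseteq s_{n+1}\subseteq\aleph_\omega$, $\ |s_n|<\aleph_n$, and $\omega_n\subseteq s_{n+1}$.

(b) For $x<y$ in $s_n$, we have $F_n(x,y)\subseteq s_n\cap x$ and $F_n(x,y)\subseteq F_{n+1}(x,y)$. For $x<y$ in $s_{n+1}$, we have $\omega_n\cap x\subseteq F_{n+1}(x,y)$.

Write $\ell(\gamma,x,y)=k$ if $x,y\in s_{k-1}$ and $\gamma\in F_k(x,y)\setminus F_{k-1}(x,y)$. Call $u=\{x_0<\dots<x_m\}\subseteq s_n$, where $m\ge2$, *$n$-secured* if there are
$$n+1=k_0\le k_1\le\dots\le k_{m-2}$$
such that $\ell(x_i,x_j,x_l)=k_i$ whenever $i<j<l\le m$.

(c) $r_n$ maps the $n$-secured sets into $\omega_n$, and $r_n(u)>r_n(u')$ whenever $u$ is a proper initial segment of $u'$.

We put $q\le p$ if each $s_n^q$ contains $s_n^p$ and the functions $F_n^q,r_n^q$ extend $F_n^p,r_n^p$. Whether a subset of $s_n^p$ is $n$-secured is then the same in $p$ and in $q$. One condition is given by $s_0=\emptyset$, $s_{n+1}=\omega_n$ and $F_{n+1}(x,y)=x$; it has no secured sets.

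Call a set of order type $\omega$ $n$-secured if all its finite initial segments of size at least 3 are. We shall use three observations.

$(\alpha)$ By (c), a condition has no infinite secured set.

$(\beta)$ Removing the least element of an infinite $n$-secured set leaves an $n'$-secured set, where $n'=k_1-1\ge n$.

$(\gamma)$ A family of fewer than $\aleph_n$ finite sets with no infinite chain of end extensions has a rank function into $\omega_n$.

**Stage B: every $\alpha<\aleph_\omega$ can be put into $s_0$.** By (a), $\alpha$ belongs to some $s_m$. So it suffices to add $\alpha\in s_{n+1}\setminus s_n$ to $s_n$.

Keep $F_n$ on the old pairs. For each new pair put
$$F_n(x,y)=F_{n+1}(x,y)\cap(s_n\cup\{\alpha\}).$$
Clauses (a) and (b) hold, and the $j$-secured sets for $j\ne n$ are unchanged.

Let $\{x_0<\dots<x_m\}$ be a new $n$-secured set, so it contains $\alpha$. Then $\alpha=x_0$.

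[Why? Otherwise some pair $x<y$ from $\{x_1,\dots,x_m\}$ contains $\alpha$. For that pair $x_0\in F_{n+1}(x,y)$ implies $x_0\in F_n(x,y)$, contradicting $k_0=n+1$.]

So no new secured set is comparable with an old one under end extension. By $(\beta)$, an infinite chain of new sets would give an infinite secured set in the old condition, contrary to $(\alpha)$. Now $(\gamma)$ extends $r_n$.

**Stage C: amalgamation.** Fix $n$. The *lower part* of a condition consists of its coordinates $\le n$, and the *upper part* of the remaining ones. We prove:

$(\delta)$ if $q_\xi$ ($\xi<\omega_{n+1}$) are conditions whose upper parts form a descending sequence, then two of them are compatible.

By GCH we may assume that the sets $s_n^\xi$ form a $\Delta$-system with root $R$. The set
$$H=\bigcup\{F_{n+1}^\xi(x,y):x<y\text{ in }R\}$$
does not depend on $\xi$, and $|H|\le\aleph_n$. Discarding at most $\aleph_n$ conditions, we may assume $(s_n^\xi\setminus R)\cap H=\emptyset$ for all $\xi$. Then $F_j^\xi(x,y)\subseteq R$ whenever $j\le n$ and $x<y$ are in $R\cap s_j^\xi$.

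There are at most $\aleph_n$ possible restrictions of a lower part to $R$. Choose $\xi<\eta$ with the same restriction.

We define $q$. Its upper part is that of $q_\eta$. For $j\le n$, let $s_j=s_j^\xi\cup s_j^\eta$. Call a pair *mixed* if it meets both $s_n^\xi\setminus R$ and $s_n^\eta\setminus R$. Unmixed pairs keep their old values. For mixed pairs in $s_j$ put
$$F_j(x,y)=F_{n+1}(x,y)\cap s_j.$$
Clauses (a) and (b) hold.

Let $j\le n$ and let $u=\{x_0<\dots<x_m\}$ be $j$-secured. As in Stage B, no pair from $u\setminus\{x_0\}$ is mixed. So $u\setminus\{x_0\}$ lies in $s_n^\xi$ or in $s_n^\eta$.

Call $u$ *old* if all of $u$ lies in one of these two sets, and *new* otherwise. Old sets already have ranks, and the two assignments agree on subsets of $R$. Initial segments of old sets are old. Also:

$(\varepsilon)$ if $u$ is new, then so is $\{x_0,x_1,x_2\}$.

[Why? By symmetry assume $u\setminus\{x_0\}\subseteq s_n^\xi$ and $x_0\in s_n^\eta\setminus R$. If the triple were old, it would lie in $s_n^\eta$, so $x_1,x_2\in R$. Then $x_0\in F_{j+1}(x_1,x_2)\subseteq H$, which is impossible.]

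Hence old and new sets are incomparable under end extension.

Consider the union of an infinite chain of new sets, with its least element removed. It has no mixed pair, so it lies in $s_n^\xi$ or in $s_n^\eta$. By $(\beta)$ it is an infinite secured set of $q_\xi$ or of $q_\eta$, contrary to $(\alpha)$. So $(\gamma)$ supplies ranks for the new sets. The resulting condition extends both $q_\xi$ and $q_\eta$.

**Stage D: cardinals are preserved.** Fix $n$. If $q\le p$, the lower part of $p$ together with the upper part of $q$ is a condition below $p$. A descending sequence of fewer than $\aleph_{n+1}$ conditions with a common lower part has its union as a lower bound.

Let $\dot\tau$ be a name for an ordinal. We claim that $p$ has an extension with the same lower part which forces $\dot\tau$ into a ground model set of size at most $\aleph_n$.

Otherwise, choose recursively a descending sequence $p_\xi$ ($\xi<\omega_{n+1}$) with the lower part of $p$, and conditions $q_\xi\le p_\xi$. Here $q_\xi$ decides $\dot\tau$ differently from all earlier $q_\eta$, and $p_{\xi+1}$ has the upper part of $q_\xi$. The $q_\xi$ are pairwise incompatible, contradicting $(\delta)$.

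Repeating this $\omega_n$ times, we see that every $\omega_n$-sequence of ordinals in the extension is covered by a ground model set of size at most $\aleph_n$. So each $\aleph_{n+1}$ is preserved, and hence so is $\aleph_\omega$. If $\aleph_{\omega+1}$ were collapsed, it would have cofinality at most some $\aleph_n$, which the covering property excludes. The forcing has size at most $\aleph_{\omega+1}$, so larger cardinals are preserved too.

**Stage E: there is no infinite free set.** In the extension, let $F_n$ and $r_n$ denote the unions along the generic filter. By Stage B, $F=F_0$ is defined on all pairs, and its values are finite.

Suppose $x_0<x_1<\cdots$ is free. If $x_i<\omega_m$, then by (b) the number $\ell(x_i,x_j,x_l)$ lies in $\{1,\dots,m+1\}$ for all $i<j<l$. Apply Ramsey's theorem successively for each first coordinate. We get a subsequence on which $\ell(x_i,x_j,x_l)=k_i$ depends only on $i$. Thinning again, we may assume $k_0\le k_1\le\cdots$.

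All finite initial segments of size at least 3 are now $(k_0-1)$-secured. Their ranks form an infinite decreasing sequence of ordinals, a contradiction. $\square_{4.1}$

**Remark 4.2.** Stage E uses that $\ell(\gamma,\cdot,\cdot)$ has finite range for each $\gamma$. This is where the proof is limited to $\aleph_\omega$, and we leave the case of $\aleph_{\omega+1}$ open.
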